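\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cH}{{\mathcal H}}
\title{Crystalline Torelli theorem for supersingular
irreducible symplectic varieties of the known types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

The known irreducible symplectic manifolds of dimension
$2n\geq 4$ fall into four deformation types. The
Beauville--Bogomolov lattice $(\Lambda,q)$ of each type is
as follows, where $U$ is the hyperbolic plane.
$$\begin{array}{lll}
K3^{[n]}: & U^3\oplus E_8(-1)^2\oplus\Z\delta, & q(\delta)=-2(n-1),\\
\mathrm{Kum}_n: & U^3\oplus\Z\delta, & q(\delta)=-2(n+1),\\
\mathrm{OG6}: & U^3\oplus\langle-2\rangle^2, & \\
\mathrm{OG10}: & U^3\oplus E_8(-1)^2\oplus A_2(-1). &
\end{array}$$
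Fix one of these types, and let $b$ be the rank of $\Lambda$.
Let $k$ be an algebraically closed field of characteristic
$p\geq 5$, where $p$ does not divide $\det\Lambda$.
Put $W=W(k)$ and $K=W[1/p]$. In order to speak of complex
fibers, we take $k$ of cardinality at most that of $\C$
and fix an embedding $\bar K\subset\C$.

As in [Ya], a smooth projective variety $X$ over $k$ is
called an {\em excellent reduction} of the given type if

(1) $X$ is the special fiber of a smooth projective scheme
over the ring of integers $V$ of a finite extension of $K$,
whose complex fiber is an irreducible symplectic manifold
of that type,

(2) $X$ has the same Hodge numbers as this complex fiber, and

(3) a non-zero 2-form on $X$ is nowhere degenerate.

\noindent
We call $X$ {\em supersingular} if its Picard number is $b$.
(See [FL] for the other notions of supersingularity, and
[FHL] for the Tate conjecture which relates them.)
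The module $H^2_{\mathrm{cris}}(X/W)$ carries a Frobenius
$\varphi$ and a Beauville--Bogomolov form $q$. This triple
is the {\em K3 crystal} of $X$.
\vspace{0.2cm}

{\bf Crystalline Torelli Problem}:
{\em Does the K3 crystal determine the birational class of
a supersingular excellent reduction of a given type?}
\vspace{0.2cm}

For K3 surfaces this is a theorem of Ogus [O2]. Yang [Ya]
extended the theorem of Ogus to the type $K3^{[n]}$ with
$p>n+1$. To our knowledge the other three types have remained
open. Over $\C$ the analogous statement for Hodge structures
is false: for $\mathrm{Kum}_n$ the second cohomology does not
distinguish a torus from its dual [Na], and for $K3^{[n]}$
there are counter-examples due to Markman [Ma1, \S 9]. The
reason is that a Hodge isometry may have the wrong determinant,
or the wrong action on the discriminant group, to come from a
deformation. We prove that this obstruction always disappears
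for supersingular varieties.
\vspace{0.2cm}

{\bf Theorem 1}. {\em Let $X$ and $Y$ be supersingular
excellent reductions of the same type $K3^{[n]}$,
$\mathrm{Kum}_n$, $\mathrm{OG6}$ or $\mathrm{OG10}$.
If their K3 crystals are isomorphic, then $X$ and $Y$ are
birational.}
\vspace{0.2cm}

There is no restriction on the Artin invariant, and $p$ may
be small compared with the dimension. Theorem 2 in {\bf 5}
is the biregular counterpart: it determines which isometries
of N\'eron--Severi lattices come from isomorphisms.

Paragraphs {\bf 1} and {\bf 2} collect known facts, and
{\bf 3} and {\bf 4} treat liftings to $W$. In {\bf 5} and
{\bf 6} we remove the obstruction by a computation of spinor
norms. In {\bf 7} and {\bf 8} we turn an isometry in
characteristic $p$ into a Hodge isometry, and {\bf 9}
finishes the proofs. The plan of lifting both varieties,
comparing them through the Kuga--Satake construction, and
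specializing the complex Torelli theorem is due to Yang [Ya].
\vspace{0.2cm}

{\bf 1}. We need four facts about complex manifolds of the
above types.

(a) If a Hodge isometry $H^2(M,\Z)\to H^2(M',\Z)$ is a parallel
transport operator, then $M$ and $M'$ are bimeromorphic. If it
also sends some K\"ahler class to a K\"ahler class, then it
is induced by an isomorphism ([Ve], [Ma1, Theorem 1.3]).

(b) Let $O^+(\Lambda)$ be the group of isometries preserving
the orientation of positive 3-spaces. Every element of
$O^+(\Lambda)$ of determinant $1$ which acts trivially on
$\Lambda^\vee/\Lambda$ is a monodromy operator. For $K3^{[n]}$
and $\mathrm{Kum}_n$ the reflection in $\delta$ is a monodromy
operator ([Ma1, Lemma 9.2], [Ma2, Theorem 1.4]). For OG6 and
OG10 the monodromy group is all of $O^+(\Lambda)$ ([MR], [On]).

(c) A projective manifold of these types has an abelian
Andr\'e motive [FFZ]. Hence a Hodge class on a product of such
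manifolds and abelian varieties is motivated [An]. In particular
it is absolute Hodge, and for varieties over $\bar K$ its
$p$-adic and de Rham components correspond under the $p$-adic
comparison isomorphism.

(d) There is a non-zero rational number $c$, depending only on
the type, such that
$$q(x,y)=c\int x\,y\,\mathrm{td}_{2n-2}.$$
Indeed, the Riemann--Roch polynomial is a polynomial in $q$
whose linear coefficient is positive [Ji]. We use this formula
to define $q$ in every cohomology theory, and we write
$q(x)=q(x,x)$. Tate twists are omitted from the notation.
\vspace{0.2cm}

{\bf 2}. Let $X$ be a supersingular excellent reduction.
Put $H=H^2_{\mathrm{cris}}(X/W)$, $S=\mathrm{Pic}(X)=\mathrm{NS}(X)$
and $S_\ell=S\otimes\Z_\ell$. By (2), the Hodge spectral sequence
of $X$ degenerates and its crystalline cohomology has no torsion.
By Mazur's theorem, $\varphi$ determines the Hodge filtration
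$F^2\subset F^1\subset H/pH$. The map $\varphi\bmod p$ has kernel
$F^1$, and its image is a line.

The lattice $H$ is obtained from the Galois lattice
$H^2_{\text{\'et}}(\Z_p)\cong\Lambda\otimes\Z_p$ of the lifting
in (1) by Kisin's functor, which commutes with duals
[BMS, Theorems 1.4 and 14.6]. Since $p\nmid\det\Lambda$, the
form $q$ is perfect on $H$. Thus $H$ is a K3 crystal in the
sense of [O1].

For $\ell\neq p$, the Kummer sequence gives
$S_\ell=H^2_{\text{\'et}}(X,\Z_\ell)\cong\Lambda\otimes\Z_\ell$.
Since $h^{1,0}=h^{0,1}=0$, the map $c_1:S/pS\to H/pH$ is injective
(cf.\ [O1, \S 1]). As $S$ has rank $b$, it follows that
$S_p=H^{\varphi=p}$ and $S\otimes K=H\otimes K$.

Let $\epsilon\in\Z_p^\times$ be a non-square. The structure
theory of [O1, \S 3] gives an orthogonal decomposition
$$S_p=N_1\oplus N_0.$$
Here $N_1$ is unimodular, and the form on $N_0$ is $p$ times
a unimodular form of rank $2\sigma_0$ which is non-split
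modulo $p$. The integer $\sigma_0\geq 1$ is the Artin invariant.
Non-splitness means that
\begin{equation}
\det N_0=(-1)^{\sigma_0}\epsilon
\quad\text{modulo squares.} \tag{2.1}
\end{equation}
Moreover
\begin{equation}
S\otimes W\subset H\subset S^\vee\otimes W,
\qquad H/(S\otimes W)\cong k^{\sigma_0}. \tag{2.2}
\end{equation}

Write $\bar\xi$ for the class of $\xi\in S$ in
$H^1(X,\Omega^1)=F^1/F^2$. We call $\xi_1,\dots,\xi_r\in S$
{\em independent} if the $\bar\xi_i$ are linearly independent
over $k$. By (2.2), the classes $\bar\xi$ span a space of
dimension at least $b-\sigma_0-1\geq 3$. Independence depends
only on the residues modulo $pS$, and every residue is
represented by an ample class. An ample class $h$ with
$\bar h\neq 0$ is called {\em admissible}.
\vspace{0.2cm}

{\bf 3}. By (3) we have $T_X\cong\Omega^1_X$. So $X$ has a
universal deformation ring $R=W[[t_1,\dots,t_{b-2}]]/I$.
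We claim that $I=0$.

Let $x:R\to V$ correspond to the lifting $\cX_V$ in (1), and
put $K'=V[1/p]$. The generic fiber is unobstructed, so it has
a universal deformation over $B_r=K'[s_1,\dots,s_{b-2}]/(s)^r$
for each $r$. This extends to a deformation of $\cX_V$ over
some $V$-order in $B_r$. In fact, in passing from $r$ to $r+1$
we may enlarge at will the lattice $J$ chosen in
$(s)^r/(s)^{r+1}$. The obstruction in $H^2(\cX_V,T)\otimes J$
is torsion, so it dies for large $J$. After a further
enlargement, an element of $H^1(\cX_V,T)\otimes J$ corrects
the generic fiber. We obtain maps $R\to B_r$ extending $x$.
The Kodaira--Spencer map over $B_r$ is injective, so they
induce isomorphisms $K'[[t-x(t)]]/(t-x(t))^r\cong B_r$.
An element of $I$ therefore has zero Taylor expansion at $x$,
and $I=0$.

The Hodge and de Rham cohomology of the universal family are
locally free near $x$. By (2) their ranks at the closed point
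are the same as at $x$. Hence they are free over $R$ and
commute with base change, and the Hodge spectral sequence
degenerates.

Let $\omega_0$ generate $H^0(X,\Omega^2)$. The form $q$ is
horizontal. Applying this on the first-order neighborhood of
a $W$-point of $R$ and reducing modulo $p$, we get
$$q(v\lrcorner\,\omega_0,\,y)=-q(\omega_0,\,v\lrcorner\,y)
\qquad (v\in H^1(T_X),\ y\in H^1(\Omega^1_X)).$$
Thus the pairing $H^1(T_X)\times H^1(\Omega^1_X)\to
H^2({\mathcal O}_X)$ is perfect.

The locus to which a line bundle $\xi$ extends is defined in
$R$ by one equation, whose differential is
$v\mapsto v\lrcorner\,\bar\xi$ (cf.\ [De]). If
$\xi_1,\dots,\xi_r$ are independent, the quotient
$R(\xi_1,\dots,\xi_r)$ by their equations is therefore a power
series ring over $W$ in $b-2-r$ variables. For admissible $h$
the family over $R(h)$ is projective. Its fibers over $W$-points
are called {\em admissible liftings}. Such a lifting $\cX$ has a
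{\em Hodge line} $F^2(\cX)\subset H^2_{\mathrm{dR}}(\cX/W)=H$,
and $F^1(\cX)=F^2(\cX)^\perp$.
\vspace{0.15cm}

{\bf Lemma 1}. {\em Let $h,a\in S$ be independent. Every
isotropic direct summand of rank one in $H$ which lifts $F^2$
and is orthogonal to $h$ and $a$ is the Hodge line of a
$W$-point of $R(h,a)$.}
\vspace{0.15cm}

{\em Proof}. Isotropic lines orthogonal to $h$ and $a$ form a
$W$-scheme $Z\subset{\mathbf P}(H)$, which is smooth of relative
dimension $b-4$ at $[F^2]$. Choose affine coordinates
$z_1,\dots,z_{b-4}$ on ${\mathbf P}(H)$ which give local
coordinates on $Z$ centered there. The Gauss--Manin connection
expresses the Hodge line over $R(h,a)=W[[t_1,\dots,t_{b-4}]]$ as
the span of a series $\sum\omega_\alpha t^\alpha/\alpha!$ with
$\omega_\alpha\in H$. Put $t=pu$. For $|\alpha|\geq 2$ the number
$p^{|\alpha|}/\alpha!$ lies in $p^2W$, and it tends to $0$. Hence
$$z(pu)/p=z_0+Lu+p\,G(u),$$
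where $z_0$ is an integral vector and $G$ is a restricted power
series over $W$. The matrix $L$ is invertible, since
$v\mapsto v\lrcorner\,\omega_0$ identifies the tangent space of
$R(h,a)$ with $\langle\bar h,\bar a\rangle^\perp$, which is the
tangent space of $Z$. By Hensel's lemma this map is a bijection
of $W^{b-4}$. \hfill$\square$
\vspace{0.2cm}

{\bf 4}. Put $m=4|\det\Lambda|$. For a projective lifting $\cX$
of $X$, specialization identifies $H^2(\cX_\C,\Z_\ell)$ with
$S_\ell$ for $\ell\neq p$, and $H^2(\cX_\C,\Z)/m$ with $S/mS$.
\vspace{0.15cm}

{\bf Lemma 2}. {\em The complex fibers of all admissible
liftings of $X$ are irreducible symplectic manifolds of the
given type. Any two of them are related by a parallel transport
operator which induces the identity on $S/mS$.}
\vspace{0.15cm}

{\em Proof}. We use the following observation. Let $V'$ be
$W$ or $V$. Let $R'$ be an integral quotient of $R\otimes_WV'$
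which has a $V'$-point and over which the family is projective.
Since $R'$ is strictly henselian, the relative cohomology with
coefficients in $\mu_m$ is constant. The family and this
trivialization descend to a finitely generated
$V'[1/p]$-subalgebra of $R'[1/p]$. Its spectrum is connected and
has a rational point, so it is geometrically connected. Hence
the complex fibers over any two $\bar K$-points of $R'$ are
deformation equivalent, by a parallel transport which is the
identity on $S/mS$.

This applies to each $R(h)$. Given admissible $h_1,h_2$, there is
by {\bf 2} an admissible $h_3$ independent of each of them, and
$R(h_1,h_3)$ and $R(h_2,h_3)$ have $W$-points. So any two
admissible liftings are related as stated. It remains to connect
them with the lifting $\cX_V$ in (1), whose polarization $L$
need not be admissible.

Choose an ample class $h$, not proportional to $L$, whose class
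in $H/pH$ lies neither in $F^2$ nor in the image of $\varphi$.
We show, by a variant of an argument of Deligne [De] and Ogus
[O1], that $L$ does not extend over $R(h)/p$.

Let $\cH$ be the second de Rham cohomology over $R(h)=W[[t]]$,
with the Frobenius $\varphi$ attached to $t_i\mapsto t_i^p$.
Modulo $p$, the kernel of $\varphi$ is $F^1$ and its image lies
in a line subbundle. Let $M$ be the $\Z_p$-module of horizontal
sections $\lambda$ with $\varphi\lambda=p\lambda$. It embeds in
$H^{\varphi=p}$, and $M\cap p\cH=pM$. If $L$ extended, the
crystalline Chern classes of $L$ and $h$ would show that $M$ has
rank at least two.

Take $\lambda\in M$ and work modulo $p$, so that $\lambda\in F^1$.
Since $\lambda$ is horizontal, its class in $F^1/F^2$ is killed
by all vector fields $v$ on $R(h)/p$. By the perfect pairing in
{\bf 3}, we have $\lambda=fh+\mu$ with $f\in k[[t]]$ and
$\mu\in F^2$. Differentiating, we see that $v\lrcorner\,\mu$ is a
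multiple of $\bar h$ for every $v$. For $\mu\neq0$ the map
$v\mapsto v\lrcorner\,\mu$ has rank $b-3>1$, so $\mu=0$.

Thus $\lambda=\tilde fh+p\nu$ in $\cH$, with $\tilde f$ a lift of
$f$. Applying $\varphi/p$ gives $(f-f^p)h\equiv\varphi(\nu)$
modulo $p$. By the choice of $h$ we get $f=f^p$, that is,
$f\in{\mathbf F}_p$. So $h$ generates $M/pM$, and $M$ has rank
one. This proves that $L$ does not extend.

Let $\Phi\in R$ be the equation of $L$. Let $\Phi_1$ be an
irreducible factor of $\Phi$ in $R\otimes_WV$ which vanishes at
the point $x$ of {\bf 3}. The restriction of $\Phi_1$ to
$R(h)\otimes_WV$ is a non-unit, and it is non-zero modulo the
maximal ideal of $V$. By Weierstrass preparation it has a zero
$y$ over a finite extension of $V$. The observation, applied to
$(R\otimes_WV)/(\Phi_1)$, connects $x$ with $y$. Applied to
$R(h)$, it connects $y$ with an admissible lifting.
\hfill$\square$
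\vspace{0.15cm}

As a consequence, $S$ has signature $(1,b-1)$. Indeed, if $h$ is
admissible and $h,\xi$ are independent, they lift together, so
they span a lattice of signature $(1,1)$; and the directions of
such $\xi$ are dense in $S\otimes{\mathbf R}$. The classes $h_3$
used above show that all admissible classes lie in one component
of $\{q>0\}$. We call it the {\em positive cone}.
\vspace{0.2cm}

{\bf 5}. Let $Y$ be a second supersingular excellent reduction
of the same type, with N\'eron--Severi lattice $S'$ and K3 crystal
$H'$. An isometry $g:S\to S'$ is called {\em crystalline} if
$g\otimes K$ maps $H$ onto $H'$. It then gives an isomorphism of
K3 crystals.

For $\ell\neq p$, let $G_\ell\subset O(S_\ell)$ be the normal
subgroup of isometries which act trivially on
$S_\ell^\vee/S_\ell$ and, if $\ell=2$, have determinant $1$.
Let $\tau$ be a parallel transport operator from the complex fiber
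of an admissible lifting of $X$ to that of an admissible lifting
of $Y$. Such operators exist by Lemma 2, and $\tau$ induces
isometries $\tau_\ell:S_\ell\to S'_\ell$ for $\ell\neq p$.
We call $g$ {\em oriented} if it preserves the positive cones and,
for some such $\tau$,
$$g\in\tau_\ell\,G_\ell\quad\text{for all }\ell\neq p.$$

{\bf Theorem 2}. {\em An isometry $g:S\to S'$ is induced by an
isomorphism between $X$ and $Y$ if and only if it is crystalline,
is oriented, and sends some ample class to an ample class.}
\vspace{0.15cm}

To prove Theorem 1, we first show that the orientation can always
be arranged.
\vspace{0.15cm}

{\bf Proposition 1}. {\em If the K3 crystals $H$ and $H'$ are
isomorphic, then there is an oriented crystalline isometry
$S\to S'$.}
\vspace{0.2cm}

{\bf 6}. ({\em Proof of Proposition 1}): Choose an operator $\tau$
as in {\bf 5} and put $\gamma_\ell=\tau_\ell$ for $\ell\neq p$.
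Let $\gamma_p:S_p\to S'_p$ be induced by an isomorphism of K3
crystals. Let $G_p\subset O(S_p)$ be the group of isometries
acting by $\pm1$ on $S_p^\vee/S_p$. By (2.2), $G_p$ preserves $H$.
Put $G=\prod_\ell G_\ell$, the product being over all primes.

The spaces $S\otimes\Q$ and $S'\otimes\Q$ are isometric at every
place. By the Hasse--Minkowski theorem we may identify both with
one space $E$, in such a way that the positive cones agree. Let
$O^+(E)$ be the group of isometries preserving this cone. Then
$\gamma=(\gamma_\ell)$ is a finite adelic point of $O(E)$.
Any element of
$$O^+(E)\cap\gamma G$$
maps $S$ onto $S'$, and is crystalline and oriented. In looking
for one, we may multiply $\gamma$ by $G$ on the right and by
$O^+(E)$ on the left. We may also compose $\tau$ with a monodromy
operator. Write $\rho_v$ for the reflection in a vector $v$.

We first treat determinants. For odd $\ell\neq p$ the group
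$G_\ell$ contains a reflection, since $\Lambda\supset U$. The group
$G_p$ contains one if $N_1\neq0$. If $N_1=0$, then $b$ is even and
the type is OG6 or OG10. In that case the reflection in a
$(-2)$-vector of $U$ is a monodromy operator, and we use it to
arrange $\det\gamma_2=\det\gamma_p$. In every case we can thus make
all the $\det\gamma_\ell$ equal. Multiplying if necessary by
$\rho_v$, where $v\in E$ and $q(v)<0$, we make them all $1$.

Next let $\theta$ be the spinor norm, so that
$\theta(\rho_v\rho_w)=q(v)q(w)$ modulo squares. The space $E$ is
indefinite of dimension at least $7$, so it represents every
rational number. Taking $v$ and $w$ of negative square, we see that
every positive rational number is the spinor norm of an element of
$O^+(E)$ of determinant $1$. For $\ell\neq p$ and
$u\in\Z_\ell^\times$, the isometry $\mathrm{diag}(u,u^{-1})$ of
$U\otimes\Z_\ell$ lies in $G_\ell$ and has spinor norm $u$. Every
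finite id\`ele is a positive rational number times an id\`ele of
units. So we may assume that
$$\theta(\gamma_\ell)=1\quad(\ell\neq p),\qquad
\theta(\gamma_p)\in\{1,\epsilon\}.$$
Suppose that $\theta(\gamma_p)=\epsilon$. There are three cases.

(i) $\mathrm{rank}\,N_1\geq2$. Then $N_1$ represents all units, and
a product of two reflections in $G_p$ has spinor norm $\epsilon$.

(ii) $N_1=0$. Then $\sigma_0=b/2$ is $4$ or $12$. By (2.1), the
element $-1\in G_p$ has spinor norm $\det N_0=\epsilon$.

(iii) $N_1=\Z_pe$. Then $b$ is odd, the type is $\mathrm{Kum}_n$ or
$K3^{[n]}$, and $\sigma_0$ is $3$ or $11$. The determinants of $S$
and $\Lambda$ agree modulo squares in $\Q_\ell$ for all
$\ell\neq p$, hence in $\Q$. Since $\det\Lambda=-q(\delta)$ and
$\sigma_0$ is odd, (2.1) gives
$$q(e)\,q(\delta)=\epsilon\quad\text{modulo squares in }\Q_p.$$
Choose $v\in E$ with $q(v)=q(\delta)$. Replace $\gamma_\ell$ by
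$\rho_v\gamma_\ell\rho_\delta$ for $\ell\neq p$, and $\gamma_p$ by
$\rho_v\gamma_p\rho_e$. This is allowed, because $\rho_v\in O^+(E)$,
$\rho_e\in G_p$, and $\rho_\delta$ is a monodromy operator by
{\bf 1}(b) which normalizes each $G_\ell$. The determinants are
unchanged, and so are the spinor norms at $\ell\neq p$. The spinor
norm at $p$ is multiplied by $\epsilon$.

In each case we reach $\theta(\gamma_\ell)=1$ for all primes $\ell$.
Then $\gamma$ lifts to a finite adelic point of $\mathrm{Spin}(E)$.
Since $E$ is indefinite, $\mathrm{Spin}(E)(\Q)$ is dense in the
finite adelic points, by strong approximation [OM, \S 104]. Its
image lies in $O^+(E)$, and $G$ is open. Hence $O^+(E)\cap\gamma G$
is not empty. \hfill$\square$
\vspace{0.2cm}

{\bf 7}. Let $h\in S$ be admissible. We recall the Kuga--Satake
construction for the family over $R(h)$, in the form given for K3
surfaces in [MP1]. Let $P$ denote the orthogonal complement of $h$
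in the relative second cohomology. There are a projective abelian
scheme ${\mathcal A}$ of positive dimension over $R(h)$ and, over
$R(h)[1/p]$, maps
$$\iota_\ell:P_\ell\to\mathrm{End}\,H^1_\ell({\mathcal A})
\quad(\ell\neq p),\qquad
\iota_{\mathrm{dR}}:P_{\mathrm{dR}}\to
\mathrm{End}\,H^1_{\mathrm{dR}}({\mathcal A})$$
of $\Q_\ell$-local systems and of bundles with connection. At each
complex point they are the realizations of one morphism $\iota$ of
rational Hodge structures of weight $0$, and
$\iota(v)^2=-q(v)\cdot\mathrm{id}$.

The construction is as follows. Embed $h^\perp\subset\Lambda$ in a
lattice $\tilde P$ with two positive squares which is unimodular at
$p$. If $p\nmid q(h)$, take $\tilde P=h^\perp$. Otherwise take the
orthogonal complement of $h+w$ in $\Lambda\oplus\Z w$, where
$q(w)=-2$. Since $R(h)$ is strictly henselian, the family has an
orientation and level structures of every level prime to $p$.
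The period map of polarized irreducible symplectic varieties is
defined over $\Q$ [Bi]. So it maps $\mathrm{Spec}\,R(h)[1/p]$ to the
prime-to-$p$ tower of Shimura varieties of $SO(\tilde P)$ with
hyperspecial level at $p$. By the extension property of integral
canonical models ([Ki], [MP2]), this map extends over the power
series ring $R(h)$. It lifts to the model for
$\mathrm{GSpin}(\tilde P)$, which is finite \'etale over the former.
We pull back the Kuga--Satake abelian scheme of [MP2] and its
Clifford action. The de Rham realization is defined over
$R(h)[1/p]$ because $\iota$ is absolute Hodge, by {\bf 1}(c).

Let $A$ be the closed fiber of ${\mathcal A}$. The $\ell$-adic
systems are constant, so $\iota_\ell$ is a map from
$h^\perp\subset S\otimes\Q_\ell$ to $\mathrm{End}\,H^1(A,\Q_\ell)$.
At a $W$-point, $\iota_{\mathrm{dR}}$ gives a map
$\iota_{\mathrm{cris}}$ from $h^\perp\subset H\otimes K$ to
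$\mathrm{End}(H^1_{\mathrm{cris}}(A/W)\otimes K)$. This map does not
depend on the $W$-point, because $\iota_{\mathrm{dR}}$ is horizontal.

If $\omega$ spans the Hodge line at a $W$-point, then at that point
\begin{equation}
F^1H^1_{\mathrm{dR}}({\mathcal A}_K)
=\ker\iota_{\mathrm{cris}}(\omega). \tag{7.1}
\end{equation}
In fact $\iota(\omega)$ kills $F^1$ for reasons of type. Its square
is zero, and its anticommutator with a suitable $\iota(\omega')$ is
the identity. So on any subspace stable under the image of $\iota$,
the kernel of $\iota(\omega)$ has exactly half the dimension.

The proof of the first assertion below is that of Madapusi Pera
[MP1].
\vspace{0.15cm}

{\bf Lemma 3}. {\em For each $\xi\in h^\perp\subset S\otimes\Q$
there is an element $\kappa(\xi)\in\mathrm{End}(A)\otimes\Q$ which
induces $\iota_{\mathrm{cris}}(\xi)$ and all the $\iota_\ell(\xi)$.
The abelian variety $A$ is supersingular.}
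\vspace{0.15cm}

{\em Proof}. The space $h^\perp$ is spanned by the projections $\xi$
of classes $\eta\in S$ with $h,\eta$ independent. At a $W$-point of
$R(h,\eta)$ such a $\xi$ is a rational $(1,1)$-class. So $\iota(\xi)$
is, up to a multiple, an endomorphism of the complex fiber of
${\mathcal A}$. It is defined over $K$, since the Galois action on
the $\ell$-adic Tate module is trivial. It extends over $W$, and its
reduction is $\kappa(\xi)$.

The $\kappa(\xi)$ commute with Frobenius and span the image of
$\iota_{\mathrm{cris}}$. Hence the summand of slope $\lambda$ in
$H^1_{\mathrm{cris}}(A/W)\otimes K$ is stable under this image. By
(7.1) it meets $F^1$ in half its dimension. Weak admissibility gives
$\lambda\geq1/2$ for every slope. By the symmetry of the slopes they
all equal $1/2$. \hfill$\square$
\vspace{0.15cm}

Now let $g:S\to S'$ be a crystalline isometry. It preserves the Hodge
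filtrations modulo $p$, hence independence. Choose independent classes
$h,a\in S$ such that $h$ is ample on $X$ and $g(a)$ is ample on $Y$.
This is possible because every residue modulo $p$ contains ample
classes. Let $\cX$ be given by a $W$-point of $R(h,a)$. By Lemma 1
applied to $Y$, there is a lifting $\cY$ of $(Y,g(h),g(a))$ over $W$
with
$$F^2(\cY)=g(F^2(\cX)).$$
Both liftings are admissible.
\vspace{0.15cm}

{\bf Proposition 2}. {\em There is a Hodge isometry
$g_B:H^2(\cX_\C,\Z)\to H^2(\cY_\C,\Z)$ which induces
$g\otimes\Z_\ell$ for every $\ell\neq p$.}
\vspace{0.2cm}

{\bf 8}. ({\em Proof of Proposition 2}): Apply {\bf 7} to $(X,h)$ and
to $(Y,g(a))$, marking the objects of the second pair by a prime.
From now on ${\mathcal A}$ and ${\mathcal A}'$ denote the abelian
schemes over $W$ attached to $\cX$ and $\cY$.

The plane $\langle h,a\rangle$ has signature $(1,1)$. Let $T$ be its
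orthogonal complement in $S\otimes\Q$, and let $C$ be the Clifford
algebra of $(T,-q)$. Up to isogeny, $C$ acts on $A$ through $\kappa$,
and on $A'$ through $\kappa'\circ g$. The action on $A'$ is faithful.
Indeed, one of the two spaces $g(T)\subset g(a)^\perp$ has even
dimension, so its Clifford algebra is simple.

By Oort's theorem, $A$ and $A'$ are isogenous to powers of one
supersingular elliptic curve. Let $D$ be its endomorphism algebra.
Then $A$ and $A'$ correspond to modules over the semisimple algebra
$C\otimes_\Q D^{\mathrm{op}}$. The second module is faithful, so it
contains every simple module. Hence for some $r$ there is a
homomorphism with finite kernel
$$u:A\to (A')^r,\qquad
u\circ\kappa(\xi)=\kappa'(g\xi)\circ u\quad(\xi\in T).$$
By Lemma 3 and linearity, we have on $H^1$
\begin{equation}
u^*\circ\iota'(g\xi)=\iota(\xi)\circ u^* \tag{8.1}
\end{equation}
for all $\xi\in T\otimes\Q_\ell$ in $\ell$-adic cohomology, and for
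all $\xi\in T\otimes K$ in crystalline cohomology.

A generator $\omega$ of $F^2(\cX)$ lies in $T\otimes K$, and $g\omega$
generates $F^2(\cY)$. By (7.1) and (8.1), $u^*$ respects the Hodge
filtrations of the two liftings. By the theorems of Serre--Tate and
Grothendieck--Messing, $u$ lifts to a homomorphism
${\mathcal A}\to({\mathcal A}')^r$ over $W$. It induces a surjection
$u^*$ on the first rational cohomology of the complex fibers.

Let $T_B\subset H^2(\cX_\C,\Q)$ and $T'_B\subset H^2(\cY_\C,\Q)$ be
the orthogonal complements of $\langle h,a\rangle$ and
$\langle g(h),g(a)\rangle$. Consider the sub-Hodge structure
$$\Gamma=\{(v,v')\in T_B\oplus T'_B\ ;\
u^*\circ\iota'(v')=\iota(v)\circ u^*\}.$$
Since $u^*$ is surjective and $\iota$ is injective, $\Gamma$ projects
injectively to $T'_B$. By (8.1), $\Gamma\otimes\Q_\ell$ contains the
graph of $g$, so by dimension it equals this graph. The same holds for
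the de Rham realization of $\Gamma$. Thus $\Gamma$ is the graph of a
rational Hodge isometry. Extend it by $h\mapsto g(h)$ and
$a\mapsto g(a)$. We obtain a Hodge isometry
$$g_B:H^2(\cX_\C,\Q)\to H^2(\cY_\C,\Q)$$
whose $\ell$-adic realization is $g\otimes\Q_\ell$ for $\ell\neq p$,
and whose de Rham realization is $g\otimes K$. In particular $g_B$
identifies the integral lattices away from $p$.

By {\bf 1}(c), $g_B\otimes\Q_p$ corresponds to $g\otimes K$ under the
$p$-adic comparison isomorphism. The liftings are over $W$, their
crystalline cohomology is torsion free, and $2\leq p-2$. So by [FM]
the lattices $H^2(\cX_\C,\Z_p)$ and $H^2(\cY_\C,\Z_p)$ are those which
the Fontaine--Laffaille functor attaches to the filtered
$\varphi$-modules $H$ and $H'$. Since $g$ is an isomorphism of these
modules, $g_B$ identifies the lattices at $p$ as well.
\hfill$\square$
\vspace{0.2cm}

{\bf 9}. ({\em Proof of Theorems 1 and 2}): Let $g$ be an oriented
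crystalline isometry, and take $h$, $a$, $\cX$, $\cY$ and $g_B$ as
above. We claim that $g_B$ is a parallel transport operator.

Let $\tau$ be an operator for which $g$ is oriented. By Lemma 2 there
is a parallel transport operator $\tau'$ from $\cX_\C$ to $\cY_\C$
which induces the same map $S/mS\to S'/mS'$ as $\tau$. The isometry
$\mu=(\tau')^{-1}g_B$ of $H^2(\cX_\C,\Z)\cong\Lambda$ is then congruent
modulo $m$ to an element of $\prod_{\ell\neq p}G_\ell$. So
$\det\mu\equiv1$ modulo $4$, and therefore $\det\mu=1$. The group
$\Lambda^\vee/\Lambda$ embeds in $\Lambda/m\Lambda$ by multiplication
by $m$, so $\mu$ acts trivially on it.

Since $g$ preserves the positive cones, $q(g(h),g(a))>0$. Here $h$ is
ample on $\cX_\C$ and $g(a)$ is ample on $\cY_\C$. Thus the Hodge
isometry $g_B$ preserves the positive cones, and $\mu\in O^+(\Lambda)$.
By {\bf 1}(b), $\mu$ is a monodromy operator. This proves the claim.

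By {\bf 1}(a), $\cX_\C$ and $\cY_\C$ are birational. Hence the generic
fibers of $\cX$ and $\cY$ are birational over a finite extension of $K$.
By (3), $X$ and $Y$ have trivial canonical bundle, so they are not
ruled. The theorem of Matsusaka and Mumford [MM, Theorem 1] now shows
that $X$ and $Y$ are birational. Together with Proposition 1, this
proves Theorem 1.

Suppose in addition that $g$ sends an ample class $h_0$ to an ample
class. Adding a large multiple of $ph_0$ to $h$ before choosing the
liftings, we may assume that $g(h)$ is ample. By {\bf 1}(a), $g_B$ is
induced by an isomorphism of polarized varieties, which we may take to
be defined over a finite extension of $K$. By [MM, Theorem 2] it
specializes to an isomorphism between $X$ and $Y$. This isomorphism
induces $g$, as one sees in $\ell$-adic cohomology.

Conversely, an isometry induced by an isomorphism is crystalline and
preserves ampleness. It is oriented, because we can use the same
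admissible lifting for $X$ and $Y$ and take $\tau$ to be the identity.
This proves Theorem 2. \hfill$\square$
\vspace{0.2cm}

{\bf Remark 1}. Suppose that $X$ and $Y$ are supersingular excellent
reductions of the same type, and that the complex fibers of their
liftings in (1) have Hodge isometric lattices $H^2(\Z)$. By {\bf 1}(c)
the isometry is Galois equivariant over a finite extension of $K$. By
[BMS] the K3 crystals are then isomorphic. Hence $X$ and $Y$ are
birational, whether or not the complex fibers are. In this sense no
counter-example to the birational Torelli problem over $\C$ survives
supersingular excellent reduction.
\vspace{0.12cm}

{\bf Remark 2}. Let $\sigma_0=1$. Then $S_p$ is determined by the type,
and $H$ corresponds to one of the two isotropic lines in
$(S_p^\vee/S_p)\otimes k$. A reflection of $N_0$ exchanges these lines.
So all supersingular excellent reductions of a given type with Artin
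invariant $1$ are birational to one another.
\vspace{0.12cm}

{\bf Remark 3}. The assumption $p\nmid\det\Lambda$ makes $H$ a K3
crystal, and $p\geq5$ is needed for the integral comparison in {\bf 8}.
We prove nothing for the remaining primes.
\vspace{0.12cm}

The argument in {\bf 6} depends on the precise lattices and monodromy
groups. In case (iii) with $p\equiv3$ modulo $4$, every element of
$G_p$ of determinant $1$ has trivial spinor norm, and the proof needs
the monodromy reflection in $\delta$. This leaves the following
question.
\vspace{0.12cm}

{\bf Question}: {\em Is there a proof of Theorem 1 which does not use
the knowledge of the monodromy group?}

\end{document}
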